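\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\Ao}{\mathring{A}}
\newcommand{\heat}{(\partial_t-\Delta)}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[SU(2)-invariant Ricci flow on $\R^4$]{SU(2)-invariant Ricci flow on $\R^4$:\\ singularity models and the sharp Type-II rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ricci flow on $\R^4$ of an arbitrary SU(2)-invariant metric whose orbits have bounded eccentricity. We show that every finite-time singularity model is the shrinking cylinder or the Bryant soliton, and that the singularity is Type-II exactly when the origin is singular. Next, for a class of metrics without necks that contains both Di Giovanni's warped Berger metrics and non-diagonal metrics, we prove that the scalar curvature at the origin is at least $(1-o(1))\,T/\big((T-t)^2|\log(T-t)|\big)$. Finally, we show that capped cylinders attain this bound. In particular, we obtain the exact blow-up rate of Perelman's standard solution.
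\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ be a complete metric of bounded curvature on a manifold $M$. By \cite{Shi,CZ}, the equation
\[
\partial_t g=-2\Ric_{g(t)},\qquad g(0)=g_0,
\]
has a unique maximal solution $(M,g(t))_{0\le t<T}$ which is complete and has bounded curvature on compact time intervals. We call it the Ricci flow starting at $g_0$. If $T<\infty$, the singularity is \emph{Type-I} when $(T-t)\sup_M|\Rm|$ stays bounded, and \emph{Type-II} otherwise. For a Type-II singularity one wants to know both the blow-up limits and the rate at which the curvature diverges.

Gu and Zhu \cite{GZ} found rotationally symmetric Type-II flows on spheres. Angenent, Isenberg and Knopf \cite{AIK15} constructed such flows with the rates $(T-t)^{-2+2/k}$, $k\ge3$, and Wu \cite{Wu} constructed flows on $\R^{n+1}$ with the rates $(T-t)^{-1-\lambda}$, $\lambda\geq1$. In these two works the initial data are chosen close to a formal solution. Related rates for the mean curvature flow and the Yamabe flow appear in \cite{IW,CDK}. Ding \cite{Ding} showed that Perelman's standard solution is modelled on the Bryant soliton, and Di Giovanni \cite{DGrot} extended this to asymptotically cylindrical rotationally symmetric metrics without minimal hyperspheres. Those results give no rate beyond Type-II.

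We work with metrics on $\R^4=\mathbb{C}^2$ that are invariant under SU(2). If $s$ is the distance from the origin $\oo$, such a metric has the form
\[
g=ds^2+G(s),
\]
where $G(s)$ is a left-invariant metric on $S^3$. We regard $G$ as a symmetric matrix relative to the unit round metric, and we set
\[
u=(\det G)^{1/3},\qquad F=\log\frac{\tr G}{3u}\ge0 .
\]
Thus $u$ is the mean squared radius of an orbit, and $F$ vanishes exactly on round orbits. We say that $g$ has \emph{bounded eccentricity} if $F$ is bounded, or equivalently if the ratios of the eigenvalues of $G$ are bounded. We write $A$ for the shape operator of the orbits, $H=\tr A$ for their mean curvature, and $\Ao$ for the traceless part of $A$.

Isenberg, Knopf and \v{S}e\v{s}um \cite{IKS} discovered that warped Berger metrics, for which $G=\mathrm{diag}(b^2,b^2,c^2)$, can become rotationally symmetric at a neckpinch on $S^1\times S^3$. Johar \cite{Johar} treated diagonal triaxial neckpinches. On other topologies Berger flows can have Ricci-flat models \cite{App}. The work closest to ours is \cite{DG}, which concerns the following class.

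\begin{definition}
$\G$ is the set of complete bounded curvature metrics on $\R^4$ with $G=\mathrm{diag}(b^2,b^2,c^2)$, such that $c\le b$, $\sup b<\infty$, $b_s\ge0$ and $H\ge0$.
\end{definition}

Di Giovanni \cite[Theorems 1 and 2]{DG} proved that flows starting in $\G$ develop a global Type-II singularity, that their singularity models are cylinders or Bryant solitons, and that the Bryant soliton appears at the origin along some sequence of times. Metrics in $\G$ have bounded eccentricity. Our first result keeps only this hypothesis: it assumes no extra U(1) symmetry, no diagonal form, no monotonicity and no bound on the size of the orbits. Convergence of flows is always in the pointed Cheeger--Gromov sense on the time interval $(-\infty,0]$.

\begin{theorem}\label{thm1}
Let $g_0$ be a complete SU(2)-invariant metric on $\R^4$ with bounded curvature and bounded eccentricity, and suppose that its Ricci flow has $T<\infty$. If $|\Rm|(p_j,t_j)\to\infty$, then the flows rescaled by $|\Rm|(p_j,t_j)$ about $(p_j,t_j)$ subconverge to the shrinking cylinder $\R\times S^3$ or to the Bryant soliton. Moreover, exactly one of the following holds.
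\begin{itemize}
\item[(I)] The curvature stays bounded near $\oo$. The singularity is Type-I, all the limits above are cylinders, and $H(\cdot,t)$ changes sign for all $t$ close to $T$.
\item[(II)] $(T-t)R(\oo,t)\to\infty$, and the flows rescaled by $R(\oo,t)$ about $(\oo,t)$ converge to the Bryant soliton as $t\nearrow T$.
\end{itemize}
\end{theorem}

For steady solitons, a related rigidity statement under SU(2) symmetry was recently obtained by Deng and Wang \cite{DW}.

We now turn to the blow-up rate. Besides $\G$ we treat a second class without necks. The universal constant $\varepsilon_0>0$ below is fixed in Lemma \ref{cone}.

\begin{definition}
$\N$ is the set of complete bounded curvature SU(2)-invariant metrics on $\R^4$ such that $\sup u<\infty$ and, for some $\Lambda\ge1$,
\[
|\Ao|\le\Lambda H,\qquad F\le\varepsilon_0\Lambda^{-2}.
\]
\end{definition}

The class $\N$ contains the rotationally symmetric members of $\G$. It also contains their small invariant perturbations supported in a compact annulus where $H>0$, and these need not be diagonal in any Milnor frame.

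\begin{theorem}\label{thm2}
Let $g_0\in\G\cup\N$. Then $T<\infty$ and alternative \textup{(II)} holds. As $t\nearrow T$ we have $\sup_{\R^4}u\sim4(T-t)$ and $\sup_{\R^4}R\sim R(\oo,t)$, and
\begin{equation}\label{lower}
\liminf_{t\nearrow T}\ \frac{(T-t)^2\,|\log(T-t)|}{T}\,R(\oo,t)\ \ge\ 1 .
\end{equation}
\end{theorem}

No assumption is made on how fast $g_0$ approaches its limit at infinity. Both the rate and the constant in \eqref{lower} are optimal.

\begin{theorem}\label{thm3}
If $g_0\in\N$ and $G(s)$ is constant for large $s$, then
\begin{equation}\label{exact}
R(\oo,t)=(1+o(1))\,\frac{T}{(T-t)^2\,|\log(T-t)|}\qquad\text{as }t\nearrow T.
\end{equation}
\end{theorem}

This rate lies strictly between those of \cite{AIK15} and those of \cite{Wu}. The proof also applies to rotationally symmetric metrics in every dimension.

\begin{corollary}\label{cor}
Let $n\ge2$, and let $g_0=ds^2+v(s)^2g_{S^n}$ be a complete bounded curvature metric on $\R^{n+1}$ with $v$ bounded and nondecreasing. Then \eqref{lower} holds. If $v$ is constant for large $s$, then \eqref{exact} holds. In particular, \eqref{exact} is the blow-up rate of Perelman's standard solution \cite{Per2}.
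\end{corollary}

The following heuristic explains the formula. Far from the origin, the deficit $\phi=\sup u-u$ nearly solves the heat equation. Its logarithmic slope is therefore at most that of a Gaussian, which gives $u_s^2\lesssim\phi^2|\log\phi|/T$. The slope $u_s$ is then carried almost unchanged along the level sets of $\phi$ until they reach the origin. This happens when $\phi=4(T-t)$, and there the slope selects a Bryant soliton with $R(\oo)=16/u_s^2$.

\subsection*{Outline.} Section 2 derives the evolution equations, and Section 3 shows that necks do not form in $\G\cup\N$. In Section 4 we control the curvature and the eccentricity by the size of the orbits. Section 5 classifies the blow-up limits, using the uniqueness theorem of Brendle \cite{Bre} and Li--Zhang \cite{LZ}. Section 6 contains the estimates behind the heuristic above. The use of the radius as a coordinate, with barriers that match a Bryant soliton, comes from \cite{AIK15,Wu,Bre}. Our barriers are adapted to the given solution, and the matching is done by a compactness argument. The theorems are proved in Section 7 and the corollary in Section 8.

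\section{Setting}

\subsection{Invariant metrics.}
The geodesics leaving $\oo$ identify $\R^4\setminus\{\oo\}$ with $(0,\infty)\times\mathrm{SU}(2)$ so that $g=ds^2+G(s)$. The eigenvalues $\lambda_1\ge\lambda_2\ge\lambda_3$ of $G$ do not depend on how an orbit is equivariantly identified with SU(2). We put
\[
\sigma=\tr G,\qquad v=\sqrt u,\qquad w=v_s,\qquad q=u_s=2vw,\qquad\text{so that}\quad H=\frac{3w}{v}=\frac{3q}{2u}.
\]
Near $\oo$ we have $G=s^2(I+O(s^2))$, and $u$ and $\sigma$ are smooth on $\R^4$. Let $\rho$ be the Ricci endomorphism of an orbit and $\bar R=\tr\rho$. Then
\begin{gather}
G_s=2GA,\qquad A_s=-A^2-\Rm(\cdot,\partial_s)\partial_s,\label{ricc}\\
\Ric(\partial_s,\partial_s)=-H_s-|A|^2,\qquad \Ric(\partial_s,\cdot)^\top=\dv A,\qquad \Ric^\top=\rho-A_s-HA,\label{ric}\\
R=\bar R-2H_s-H^2-|A|^2.\label{scal}
\end{gather}
We often use the following consequence of the Riccati equation \eqref{ricc}. If $s_0>r$ and $|\Rm|\le r^{-2}$ for $|s-s_0|\le r$, then $|A|\le C/r$ at $s_0$. Indeed, otherwise $A$ would blow up on one side of $s_0$.

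For $\{i,j,k\}=\{1,2,3\}$ the eigenvalues of $\rho$ satisfy
\begin{equation}\label{milnor}
\rho_i=\frac{2(\lambda_i^2-(\lambda_j-\lambda_k)^2)}{\lambda_1\lambda_2\lambda_3},\qquad
\rho_i-\rho_j=\frac{4(\lambda_i-\lambda_j)(\lambda_i+\lambda_j-\lambda_k)}{\lambda_1\lambda_2\lambda_3}.
\end{equation}
In particular $\rho_1\ge2/\lambda_1$. Schur's inequality and the AM--GM inequality give $\sum\lambda_i\rho_i\ge6$ and $\bar R\le6/u$. Hence
\[
E=4-\tfrac23u\bar R
\]
is a smooth, scale-invariant, nonnegative function of $G$ that vanishes on round metrics. When $F$ is bounded, $F$ is comparable to $(\lambda_1-\lambda_3)^2/u^2$, and
\begin{equation}\label{Ebounds}
E\le CF,\qquad |E_s|\le C\sqrt F\,|\Ao|,\qquad
\rho_s=\frac1u\Big(8\Ao-\frac43H\,I\Big)+O\Big(\frac{\sqrt F\,|A|}{u}\Big),
\end{equation}
with constants depending only on $\sup F$. The last formula comes from linearizing \eqref{milnor} at a round metric.

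\subsection{The Ricci flow equations.}
By uniqueness the flow remains SU(2)-invariant. For a radial function $h$ we have $\Delta h=h_{ss}+Hh_s$ and $[\partial_t,\partial_s]h=\Ric(\partial_s,\partial_s)h_s$. Therefore
\begin{equation}\label{comm}
\heat h_s=\partial_s\heat h-|A|^2h_s .
\end{equation}

\begin{lemma}
Away from the origin,
\begin{align}
\heat u&=-\frac{q^2}{u}-4+E,\qquad \heat\sigma\le-12,\label{equ}\\
\heat F&\le-\frac{8(\lambda_1-\lambda_3)^2}{3\sigma\lambda_1\lambda_2},\label{eqF}\\
\heat H&=-|A|^2H+\frac{4-E}{u}H+\frac{3E_s}{2u},\label{eqH}\\
\heat|\Ao|&\le-|A|^2|\Ao|-\frac{\tr(\rho_s\Ao)}{|\Ao|}\qquad\text{where }\Ao\ne0.\label{eqA}
\end{align}
\end{lemma}

\begin{proof}
The radial geodesics may twist in time. Fix a time, and use the identification with $(0,\infty)\times\mathrm{SU}(2)$ given by the metric at that time. Nearby metrics then have a lapse $\xi$ and a left-invariant shift $W$, and $A=\frac1{2\xi}G^{-1}(G_x-\mathcal L_WG)$, where $x$ is the fixed radial coordinate. At the chosen time $\xi=1$, $W=0$, and by \eqref{ric}
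\[
G_t=2G(A_s+HA-\rho),\qquad \xi_t=H_s+|A|^2,\qquad W_t=-2(\dv A)^\sharp .
\]
Taking traces gives $\heat\log u=-\frac23\bar R$. This is the first equation in \eqref{equ}, and with \eqref{comm} it gives \eqref{eqH}.

Since $G_{ss}=4GA^2+2GA_s$, we have $\heat\sigma=-4\tr(GA^2)-2\sum\lambda_i\rho_i\le-12$. By Cauchy--Schwarz $\sigma_s^2\le4\sigma\tr(GA^2)$, so
\[
\heat F\le-\frac2\sigma\sum_i\lambda_i\rho_i+\frac23\bar R=-\frac{2}{3\sigma}\sum_{i<j}(\lambda_i-\lambda_j)(\rho_i-\rho_j).
\]
Insert \eqref{milnor}. The term $(1,2)$ is nonnegative, and the other two numerators add up to $4$ times
\[
\lambda_3\big[(\lambda_1-\lambda_3)^2+(\lambda_2-\lambda_3)^2\big]+(\lambda_1-\lambda_2)\big[(\lambda_1-\lambda_3)^2-(\lambda_2-\lambda_3)^2\big]\ge\lambda_3(\lambda_1-\lambda_3)^2 .
\]
This proves \eqref{eqF}. Finally, differentiating the formula for $A$ gives
\[
A_t=A_{ss}+HA_s-|A|^2A-\rho_s+[A,G^{-1}G_t]-\tfrac12G^{-1}\mathcal L_{W_t}G .
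\]
Take the trace against $\Ao$. The commutator drops out. After integration by parts on the homogeneous orbit, the last term contributes $-2|\dv A|^2\le0$. Since $A_s$ is self-adjoint, Kato's inequality gives \eqref{eqA}.
\end{proof}

We use the maximum principle in the following form \cite[Chapter 12]{Chow}. On a compact time interval, and on $\R^4$ or the complement of a ball, let $Z$ be bounded above by a function of linear growth. If $\heat Z\le CZ$ in the barrier sense wherever $Z>0$, and $Z\le0$ on the parabolic boundary, then $Z\le0$.

From now on $g_0$ has bounded eccentricity, and $C$ denotes a positive constant that depends on the flow and may change from line to line.

\begin{lemma}\label{basic}
We have $\sup F(\cdot,t)\le\sup F(\cdot,0)$ and $\heat F\le-C^{-1}F/u$. If $T'<T$, then outside any ball about $\oo$ the quantities $|A|$, $|A_s|$ and $1/u$ are bounded on $[0,T']$.
\end{lemma}

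\begin{proof}
The metrics $g(t)$, $t\le T'$, are uniformly equivalent, so $F$ is bounded on $[0,T']$. The first two claims now follow from \eqref{eqF}. The Riccati equation bounds $A$ and $A_s$, and then the Gauss equation bounds $\rho$. Since $\rho_1\ge2/\lambda_1\ge C^{-1}/u$, the bound on $1/u$ follows.
\end{proof}

\subsection{The Bryant soliton.}
A \emph{$\kappa$-solution} is a complete non-flat ancient flow with bounded nonnegative curvature operator which is $\kappa$-noncollapsed at all scales. We use the following theorem, due to Brendle \cite{Bre} in dimension three and to Li and Zhang \cite[Theorem 1.5]{LZ} in higher dimensions: \emph{a noncompact rotationally symmetric $\kappa$-solution with positive curvature operator is the Bryant soliton, up to scaling.}

On the Bryant soliton $R$ is largest at the tip $\oo$, where it is constant in time. The slope $w$ decreases strictly from $1$ to $0$, the function $u$ is unbounded, and $w^2=c_1u^{-1}+O(u^{-2})$ with $c_1>0$ \cite[Proposition 1]{AIK11}. Hence $q$ has a positive limit $q_\infty$ at infinity, and there is a scale-invariant constant $C_B$ such that
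\begin{equation}\label{bryant}
\Big|\log\frac{q}{q_\infty}\Big|\le C_B\frac{q^2}{u}\quad\text{wherever }q^2\le u,\qquad\text{while}\quad q_\infty=\frac{4}{\sqrt{R(\oo)}} .
\end{equation}
To obtain the value of $q_\infty$, let $\psi$ be the soliton potential and let $s\to\infty$ in the identities $2(1-w^2)-vv_{ss}=\frac12q\psi_s$ and $R+\psi_s^2=R(\oo)$.

\section{Ricci flow without necks}

\begin{lemma}\label{cone}
If $\varepsilon_0$ is a sufficiently small universal constant and $g_0\in\N$, then $|\Ao|\le\Lambda H$ on $[0,T)$.
\end{lemma}

\begin{proof}
Let $Z=|\Ao|-\Lambda H$, which is negative near $\oo$. By Lemma \ref{basic}, $\Lambda\sqrt F\le\sqrt{\varepsilon_0}$ for all times. From \eqref{Ebounds}, \eqref{eqH} and \eqref{eqA} we get, with $C$ universal,
\[
\heat Z\le-|A|^2Z+\frac1u\big(-8|\Ao|-4\Lambda H+C\sqrt{\varepsilon_0}\,|A|\big).
\]
At zeros of $\Ao$ this holds in the barrier sense, with $0$ as a lower barrier for $|\Ao|$. Where $Z>0$ we have $-4\Lambda H=4Z-4|\Ao|$ and $|A|\le|\Ao|+|H|\le2|\Ao|+Z$. So if $C\sqrt{\varepsilon_0}\le6$, then $\heat Z\le10Z/u$ there. We conclude by Lemma \ref{basic} and the maximum principle.
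\end{proof}

For $g_0\in\G$ we write $f=\log(b/c)$ and $\beta=b_s/b$, so that $f_s=3\beta-H$. By \cite[Sections 2.4, 3.2 and 4.1]{DG}, the flow keeps the Berger form, $f$ is bounded, and $f,\beta,H\ge0$. Here $F$ is comparable to $f^2$, $|\Ao|\le|f_s|\le C|A|$, and \eqref{milnor} gives
\begin{equation}\label{berger}
\heat f=-\frac4{b^2}(1-e^{-2f}),\qquad E_s=\frac{32}{9}\big(e^{-2f/3}-e^{-8f/3}\big)f_s .
\end{equation}

\begin{lemma}\label{noneck}
Let $g_0\in\G\cup\N$. Then $T<\infty$, $u$ is bounded, $H>0$ for $t>0$, and
\begin{equation}\label{Eslow}
E_s\ge-C\sqrt F\,H .
\end{equation}
As $s\to\infty$, the functions $u$ and $E$ converge, locally uniformly in time, to functions $U(t)$ and $E_\infty(t)$ with $U'=-4+E_\infty$.
\end{lemma}

\begin{proof}
The function $\sigma$ is bounded at $t=0$, so \eqref{equ} gives $3u\le\sigma\le\sup\sigma(\cdot,0)-12t$. Inequality \eqref{Eslow} follows from \eqref{Ebounds} and Lemma \ref{cone} in $\N$, and from \eqref{berger} and $f_s\ge-H$ in $\G$. The strong maximum principle applied to \eqref{eqH} then gives $H>0$.

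We have $|A|\le CH$ in $\N$ and $|A|\le C(H+\beta)$ in $\G$. Since $u$ and $b$ are bounded, $|A|$ is integrable at infinity, so $G$ converges there. The convergence of $u$ and $E$ is locally uniform in time because both are locally Lipschitz in time, uniformly in space. For $t>0$, Shi's estimates bound $A_{ss}$, so $A$ and $A_s$ tend to $0$ at infinity. We may thus pass to the limit in the time integral of \eqref{equ}.
\end{proof}

\begin{lemma}\label{bergercone}
Let $g_0\in\G$ and $f_\infty(t)=\lim_{s\to\infty}f$. Either $f_\infty\equiv0$, or for every $t_0\in(0,T)$ there is $\Lambda$ such that $|\Ao|\le\Lambda H$ on $[t_0,T)$.
\end{lemma}

\begin{proof}
Passing to the limit in \eqref{berger} as above gives $|f_\infty'|\le Cf_\infty$ on compact time intervals. So we may assume that $f_\infty>0$ for all times. With $\mu=c^2/b^2\le1$, formula \eqref{comm} gives
\begin{align*}
(\partial_t-\Delta+|A|^2)\beta&=b^{-2}\big((8-16\mu)\beta+4\mu H\big),\\
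(\partial_t-\Delta+|A|^2)H&=b^{-2}\big(16(1-\mu)\beta+4\mu H\big).
\end{align*}
Hence, for $0\le\varepsilon(t)\le1$, the function $Z=H-\varepsilon\beta$ satisfies
\[
\Big(\partial_t-\Delta+|A|^2-\frac{4\mu(1-\varepsilon)}{b^2}\Big)Z\ge\Big(\frac{8(1-\mu)}{b^2}-\varepsilon'\Big)\beta .
\]
On $[t_0/2,t_0]$ the function $(1-\mu)/b^2$ has a positive lower bound outside some ball. On that ball $H\ge C^{-1}\beta$, since $H>0$ and $H/\beta\to3$ at $\oo$. Taking $\varepsilon=\varepsilon_1(t-t_0/2)$ with $\varepsilon_1>0$ small, we get $Z\ge0$ up to time $t_0$. For $t\ge t_0$ we keep $\varepsilon$ constant, and $Z\ge0$ persists. Thus $\beta\le CH$ on $[t_0,T)$, which gives the claim.
\end{proof}

\section{Analysis of the Ricci flow}

In Sections 4 and 5 we assume only the hypotheses of Theorem \ref{thm1}. The first estimate is a version of the monotonicity of the Hawking mass. Choose $k\ge0$ with $R\ge-12k$ at $t=0$, and hence for all times.

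\begin{lemma}\label{grad}
$w^2\le1+ku$.
\end{lemma}

\begin{proof}
From \eqref{scal}, $\bar R\le6/u$ and $|A|^2\ge H^2/3$ we get $uR\le6(1-w^2-vv_{ss})$. Let $m=u(1+ku-w^2)$. Then
\[
m_s=2vw\,(1+2ku-w^2-vv_{ss})
\]
is a nonnegative multiple of $w$. Start at a point with $w\ne0$ and move in the direction in which $v$ decreases. Then $m$ does not increase. We either reach $\oo$ or a zero of $w$, where $m\ge0$, or we go to infinity, and then $w\to0$ along a sequence. In each case $m\ge0$ at the starting point.
\end{proof}

\begin{lemma}\label{round}
There is $\delta\in(0,1/2]$ such that $F\le Cu^{2\delta}$.
\end{lemma}

\begin{proof}
By \eqref{equ} and Lemma \ref{grad}, for $\gamma>0$,
\[
\heat u^\gamma\ge-\Big(\frac{4\gamma(1+\gamma)}{u}+4\gamma^2k\Big)u^\gamma .
\]
For small $\gamma$, the function $e^{4\gamma^2kt}u^\gamma$ is therefore a supersolution of the linear inequality for $F$ in Lemma \ref{basic}. At $t=0$ we have $F\le Cu^\gamma$, because $F=O(s^2)$ near $\oo$ and $u$ is bounded below elsewhere. Apply the maximum principle and set $\delta=\gamma/2$.
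\end{proof}

\begin{lemma}\label{curv}
Let $\bar u=\min\{u,1\}$. Then $\bar u\,(|\Rm|+|A|^2)+|\partial_t\bar u|\le C$.
\end{lemma}

\begin{proof}
We have $|\partial_t\bar u|\le C\bar u|\Rm|$, and $\sqrt{\bar u}$ is uniformly Lipschitz in space by Lemma \ref{grad}. In view of the Riccati equation it is enough to bound $\bar u|\Rm|$.

If this is unbounded, choose $(p_j,t_j)$ with $t_j\to T$ at which $\bar u|\Rm|$ tends to infinity and is at least half its supremum over $[0,t_j]$. Let $\bar u_j$ and $Q_j$ be the values of $\bar u$ and $|\Rm|$ there. Then $|\partial_t\bar u|\le CQ_j\bar u_j$ up to time $t_j$, and $Q_j\bar u_j\to\infty$. So $\bar u\ge\bar u_j/4$, and hence $|\Rm|\le8Q_j$, within distance $3Q_j^{-1/2}$ of the orbit of $p_j$, for a backward time interval of length $C^{-1}Q_j^{-1}$.

Rescale so that $Q_j=1$, and consider the annulus $|s-s(p_j)|\le1$ at time $t_j$. By Shi's estimates and \eqref{ricc}, $A$, $A_s$ and $A_{ss}$ are bounded on it. The rescaled $u$ tends to infinity, so the intrinsic curvature of the orbits tends to $0$. By Lemma \ref{grad}, $H\to0$. Also $R\ge-o(1)$. Integrating \eqref{scal} gives $\int|A|^2ds\to0$, so $A\to0$ and $A_s\to0$ uniformly. The Gauss, Codazzi and Riccati equations now give $\Rm\to0$. This contradicts $Q_j=1$.
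\end{proof}

\section{Singularity models}

\subsection{Local limits.}
Let $p_j\ne\oo$, $t_j\ge T/2$ and $u(p_j,t_j)\to0$. Rescale the flow by $u(p_j,t_j)^{-1}$ about $(p_j,t_j)$. Consider an annulus and a time interval of bounded size on which the rescaled $u$ stays between two positive constants. Lemma \ref{curv} shows that this is the case in a backward parabolic neighbourhood, of fixed size, of the orbit of $p_j$. On such a region, Lemma \ref{curv} and Shi's estimates bound $\Rm$, $A$ and all their derivatives. So a subsequence converges smoothly to a possibly incomplete Ricci flow, which we call a \emph{local limit}.

By Lemmas \ref{grad} and \ref{round}, a local limit has the form $ds^2+v^2g_{S^3}$ with $|w|\le1$. In particular,
\begin{equation}\label{umb}
u|\Ao|^2\to0\quad\text{as }u\to0,\ \text{uniformly for }t\ge T/2 .
\end{equation}
On a local limit $v_t=v_{ss}-2(1-w^2)/v$. Differentiating, and writing $Y=vv_{ss}$, we get
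\begin{align}
w_t&=w_{ss}+\frac wv w_s+\frac{2(1-w^2)}{u}\,w,\label{eqw}\\
Y_t&=Y_{ss}-\frac wvY_s-\frac1u\big(2Y^2+4w^2Y+4w^2(1-w^2)\big).\label{eqY}
\end{align}
The quantity $Y$ was studied in the rotationally symmetric case by Angenent and Knopf \cite{AK}. The next lemma replaces the Hamilton--Ivey estimate, and it also excludes cones, as in Perelman's canonical neighbourhood argument.

\begin{lemma}\label{concave}
Every local limit has $v_{ss}\le0$. For each $\varepsilon\in(0,1/2]$ there are $u_\varepsilon,c_\varepsilon>0$ such that, at any point $(p,t)$ with $0<u\le u_\varepsilon$, the following hold.
\begin{itemize}
\item[(a)] If $\varepsilon\le|w|\le1-\varepsilon$, then $vv_{ss}\le-c_\varepsilon$.
\item[(b)] $w>-\varepsilon$.
\item[(c)] If $w\ge\varepsilon$, then $w>\varepsilon$ in the open ball bounded by the orbit of $p$.
\end{itemize}
\end{lemma}

\begin{proof}
On compact time intervals, $u\to0$ forces $p\to\oo$, and then $w\to1$ and $vv_{ss}\to0$. So only sequences with $t_j\to T$ matter. Let $m=\limsup_{u\to0}vv_{ss}$, which is finite by Lemma \ref{curv}. If $m>0$, then some local limit has $Y\le m$, with equality at the base point. This contradicts \eqref{eqY}. Hence $Y\le0$ on all local limits. If (a) failed, some local limit would have $Y=0$ and $0<|w|<1$ at the base point, which again contradicts \eqref{eqY}.

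Now suppose that $|w|\ge\varepsilon$ and $u\le u_\varepsilon$, and move in the direction in which $v$ decreases. By (a), $|w|$ is strictly increasing in this direction whenever it equals $\varepsilon$. So $|w|>\varepsilon$ until $v$ vanishes, which can happen only at $\oo$. This proves (b) and (c).
\end{proof}

\begin{lemma}\label{core}
For each $\varepsilon\in(0,1/2]$ there are $u'_\varepsilon,C_\varepsilon>0$ with the following property. If $t\ge T/2$, $0<u(p,t)\le u'_\varepsilon$ and $w(p,t)\ge\varepsilon$, then $|\Rm|(\cdot,t)\le C_\varepsilon/u(p,t)$ on the ball bounded by the orbit of $p$.
\end{lemma}

\begin{proof}
Otherwise there are $(p_j,t_j)$ with $u\to0$ and $w\ge\varepsilon$, and enclosed closed balls $\mathsf B_j$, such that after rescaling as above $\sup_{\mathsf B_j}|\Rm|(\cdot,0)\to\infty$. The derivative bounds give $\tau>0$ such that $w\ge\varepsilon/2$ and $1/2\le u\le2$ on $\partial\mathsf B_j\times[-\tau,0]$. By Lemma \ref{concave}(c), $w\ge\varepsilon/2$ on $\mathsf B_j\times[-\tau,0]$.

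Let $(p_j',t_j')$ maximize $(t+\tau)|\Rm|$ on this set, and let $Q_j=|\Rm|(p_j',t_j')$. Then $(t_j'+\tau)Q_j\to\infty$, and $|\Rm|\le2Q_j$ on $\mathsf B_j$ during the second half of $[-\tau,t_j']$. Rescale again by $Q_j$. The radius of $\mathsf B_j$ tends to infinity. The point $p_j'$ stays at bounded distance from $\oo$, since $v\ge\varepsilon s/2$ and $u|\Rm|\le C$. The injectivity radius at $\oo$ is infinite. So the slices at time $t_j'$ subconverge smoothly to a complete non-flat rotationally symmetric metric on $\R^4$, on which $w$ is nonincreasing and $\varepsilon/2\le w\le1$.

As the limit is not flat, $w$ stays in a compact subset of $(0,1)$ for large $s$. There Lemma \ref{concave}(a) gives $w_s\le-C^{-1}/v\le-C^{-1}/s$. This is impossible.
\end{proof}

\subsection{Complete limits.}

\begin{proposition}\label{blowup}
Let $p_j\ne\oo$, $t_j\ge T/2$, $u(p_j,t_j)\to0$ and $w(p_j,t_j)\to w_0$. Then $w_0\in[0,1]$, and the flows rescaled by $u(p_j,t_j)^{-1}$ subconverge to the shrinking cylinder if $w_0=0$, to the Bryant soliton if $0<w_0<1$, and to flat $\R^4$ if $w_0=1$. In the last two cases $\oo$ converges to the centre of symmetry.
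\end{proposition}

\begin{proof}
By \eqref{equ}, $u_t=2vv_{ss}+4w^2-4+E$. So $-C\le u_t\le o(1)$ as $u\to0$. On each compact interval of rescaled times $t\le0$, the rescaled $u(p_j,t)$ therefore stays between two positive constants, and we obtain a local limit along the whole line $\{p_j\}\times(-\infty,0]$. On it $0\le w\le1$, by Lemma \ref{concave}(b). Let $\omega(t)$ be the limit of $w(p_j,t)$.

Suppose that $\omega(t_*)=0$. By the strong maximum principle for \eqref{eqw}, $w$ vanishes on the limit slice at time $t_*$. So this slice extends to a complete round cylinder. Since $|u_t|\le C$, the limit is defined and complete on $\R\times S^3$ for $t$ near $t_*$. At such times $v$ is positive and concave on $\R$, hence constant. The zero set of $\omega$ is thus open and closed. If $w_0=0$, the limit is the shrinking cylinder.

If $w_0>0$, then $\omega>0$ for all $t\le0$. Lemma \ref{core} bounds the rescaled curvature inside the orbit of $p_j$, uniformly on compact time intervals. At bounded distance outside this orbit we have $u\ge1-o(1)$, by Lemma \ref{concave}(b) and $u_t\le o(1)$, so Lemma \ref{curv} bounds the curvature there. By Lemma \ref{concave}(c), $\oo$ is at bounded distance from $p_j$. Hamilton's compactness theorem gives a complete ancient limit on $\R^4$, with bounded curvature on compact time intervals. It is rotationally symmetric with $0\le w\le1$ and $v_{ss}\le0$, so its curvature operator is nonnegative. Hamilton's Harnack inequality gives $R_t\ge0$, so the curvature is bounded.

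Assume that the limit is not flat. Then no time slice is flat, so on each slice $w$ takes a value in $(0,1)$. At such a point the curvature operator is positive, by Lemma \ref{concave}(a). By Hamilton's strong maximum principle it is positive everywhere.

To check noncollapsing, suppose that $|\Rm|\le r^{-2}$ on $B(p,r)$, so that $1-w^2\le v^2/r^2$ there. Follow the outward radial ray from $p$. At distance $r/2$ we must have $v\ge r/4$, since otherwise $w\ge0.9$ along this whole segment, which is absurd. So $v\ge r/4$ between the distances $r/2$ and $3r/4$, and $B(p,r)$ has volume at least a universal multiple of $r^4$.

The limit is therefore a $\kappa$-solution, and it is the Bryant soliton by \cite{LZ}. Away from the centre, $w<1$ on the Bryant soliton and $w=1$ on flat space, which distinguishes the last two cases.
\end{proof}

For $t\ge T/2$, let $r(t)$ be the value of $u$ on the innermost orbit where $w=1/2$, with $r(t)=\infty$ if there is none. Proposition \ref{blowup} and Lemma \ref{core} give two facts.
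\begin{itemize}
\item[(A)] If $r(t_j)\to0$, then the flows rescaled by $r(t_j)^{-1}$ about $(\oo,t_j)$ subconverge to the Bryant soliton. In particular $R(\oo,t_j)\to\infty$.
\item[(B)] If $r(t)\ge r_0>0$, then $w\ge1/2$ and $|\Rm|\le C$ on $B_{g(t)}(\oo,C^{-1})$, where $C=C(r_0)$.
\end{itemize}

\begin{proposition}\label{dichotomy}
If $\inf r>0$, then alternative \textup{(I)} of Theorem \ref{thm1} holds. If $\inf r=0$, then alternative \textup{(II)} holds.
\end{proposition}

\begin{proof}
Let $\inf r>0$. By (B) and distance distortion, there is a fixed ball $\Omega$ about $\oo$ such that, for $t\ge T/2$, the curvature is bounded on $\Omega$, and $s$ and $u$ are bounded below on $\partial\Omega$. Along any sequence outside $\Omega$ with $u\to0$ we have $w\to0$, since otherwise Lemma \ref{concave}(c) would give $v\ge\varepsilon s$. So the corresponding limits are cylinders. It follows that there is $u_*>0$ such that $u_t\le-1$ at points outside $\Omega$ with $u\le u_*$. Since $u$ stays positive until time $T$, we get $u\ge\min\{u_*,T-t\}$ outside $\Omega$. By Lemma \ref{curv} the flow is Type-I.

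At a finite-time singularity one always has $\sup|\Rm|\ge C^{-1}/(T-t)$. So for $t$ near $T$ there is a point outside $\Omega$ with $u\le C(T-t)$. This is less than the value of $u$ on $\partial\Omega$. Hence $H<0$ somewhere, while $H>0$ near $\oo$.

Now let $\inf r=0$. By (A), $R(\oo,t_j)\to\infty$ for some $t_j\to T$. By (A) and (B), the limit at $\oo$ along \emph{any} such sequence is the Bryant soliton, on which $R$ is constant in time at the tip. So for each $\varepsilon>0$ we have $|\frac{d}{dt}R(\oo,t)^{-1}|\le\varepsilon$ whenever $R(\oo,t)$ is large enough. Integrating backwards from $t_j$ and letting $j\to\infty$ gives $0<R(\oo,t)^{-1}\le\varepsilon(T-t)$ for $t$ near $T$. Thus $(T-t)R(\oo,t)\to\infty$, and (II) follows.
\end{proof}

\section{The profile of a flow without necks}

In this section $g_0\in\G\cup\N$. Since $H\ge0$, alternative (II) holds. We set
\[
\phi=U(t)-u\ge0,\qquad\text{so that}\qquad\phi_s=-q,\qquad\heat\phi=\frac{q^2}{u}+E_\infty-E .
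\]

\subsection{The singularity is global.}
For $g_0\in\G$, the fact that the singularity is global is part of \cite[Theorem 2]{DG}. We give an argument that covers both classes.

\begin{lemma}\label{global}
$U(t)\sim4(T-t)$ as $t\nearrow T$.
\end{lemma}

\begin{proof}
Since $U'=-4+E_\infty$ and $E_\infty\le CU^{2\delta}$, it suffices to show that $U\to0$. Suppose not. As $|u_t|\le C$, there is an orbit near which $u$ is bounded below up to time $T$. Near it the flow extends smoothly to $t=T$. By \eqref{eqH}, \eqref{Eslow} and the strong maximum principle, $w\ge C^{-1}$ on this orbit for $t\in[T/2,T)$. From \eqref{comm} and \eqref{equ} we compute
\[
\heat w=-\frac{2w}{v}w_s+\frac wu\Big(2-2w^2-\frac E2-u|\Ao|^2\Big)+\frac{E_s}{2v},
\]
and $E_s/2v\ge-Cu^{\delta}w/u$ by \eqref{Eslow}. Consider an interior spatial minimum of $w$ with $w\le1/2$. If $u$ is small, then $w_t\ge0$ there by \eqref{umb}. Otherwise $w_t\ge-Cw$. Hence $w\ge C^{-1}$ on the enclosed ball up to time $T$. This contradicts (II), because $w\to0$ at infinity on the Bryant soliton.
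\end{proof}

\begin{lemma}\label{errors}
Let $t_0\in(0,T)$, or $t_0\in[0,T)$ if $g_0\in\N$. On $[t_0,T)$,
\[
-Cu^{\delta-1}q\le E_s\le Cu^{\delta-1}(q+\phi),\qquad|E-E_\infty|\le Cu^{\delta-1}\phi .
\]
\end{lemma}

\begin{proof}
The lower bound on $E_s$ follows from \eqref{Eslow} and Lemma \ref{round}. If $|\Ao|\le\Lambda H$, then $|E_s|\le Cu^{\delta-1}q$, and integration out to infinity gives the last inequality. By Lemmas \ref{cone} and \ref{bergercone}, only the case $g_0\in\G$, $f_\infty\equiv0$ remains.

In this case $E_\infty=0$, and $f_s\ge-H$ gives $f\le\frac32\log(U/u)\le\frac32\phi/u$. Hence $E\le Cf^2\le Cu^{\delta-1}\phi$. Considering the regions $u\ge U/2$ and $u\le U/2$ separately, we also get $f\le C_1\phi/U$, with $C_1$ independent of time. Choose $t_2$ close to $T$. For $t\ge t_2$, formula \eqref{berger} gives
\[
\heat\Big(\frac{C_1\phi}{U(t_2)}-f\Big)\ge\frac{(C^{-1}-CC_1f)\,f}{U(t_2)}\ge0,
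\]
because $\sup f\le CU^\delta\to0$. So $f\le C\phi$ for all times. Lemma \ref{curv} now gives $E_s\le Cf|A|\le Cu^{-1/2}\phi\le Cu^{\delta-1}\phi$.
\end{proof}

\begin{lemma}\label{small}
$\sup_{\R^4}\big(q^2\phi^{-3/2}U^{1/2}\big)\to0$ as $t\nearrow T$.
\end{lemma}

\begin{proof}
The quantity is scale-invariant, so rescale to make $U(t)=1$. Fix $\varepsilon>0$. At points with $u\ge\varepsilon$, the limits given by Proposition \ref{blowup} have bounded $u$ at time $0$, so they are cylinders. Hence $q$ and $\partial_s^4u$ tend to $0$ uniformly on $\{u\ge\varepsilon\}$. Since $q\le C\sqrt u$, we get $\sup q\to0$. This proves the claim where $u\le1/2$. If $u(s)\ge1/2$, then $0\le\phi\le\phi(s)$ on $[s,\infty)$. The Landau--Kolmogorov inequality on this half-line gives
\[
q(s)\le C\phi(s)^{3/4}\sup_{[s,\infty)}|\partial_s^4u|^{1/4}=o(1)\,\phi(s)^{3/4}.\qedhere
\]
\end{proof}

\subsection{The profile at infinity.}
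We use Hamilton's gradient estimate, in the form proved for the Ricci flow by Zhang \cite{Zhang}. If $0<h\le h_{\max}$ solves the heat equation for $t>t_0$, then
\begin{equation}\label{hamilton}
|\nabla\log h|^2\le\frac{1}{t-t_0}\log\frac{h_{\max}}{h}.
\end{equation}
This is the maximum principle for the subsolution $(t-t_0)|\nabla h|^2/h-h\log(h_{\max}/h)$.

\begin{lemma}\label{gauss}
Let $\phi(p_j,t_j)\to0$ and $t_j\to t_*\in(0,T)$. Then
\[
\limsup_{j\to\infty}\frac{q^2}{\phi^2|\log\phi|}(p_j,t_j)\le\frac1{t_*}.
\]
Under the hypotheses of Theorem \ref{thm3}, the limit exists and equals $1/t_*$.
\end{lemma}

\begin{proof}
Fix $t_0<t_*$ as in Lemma \ref{errors}, and fix $T'\in(t_*,T)$. We work on $[t_0,T']$, and constants may depend on this interval. Near $\oo$ the function $\phi$ is bounded below. Elsewhere $1/u$ and $\phi_{ss}$ are bounded, so $\phi\ge0$ and Taylor's formula give $q^2\le C\phi$. With Lemma \ref{errors} we obtain $|\heat\phi|\le C\phi$. Let $h$ be the bounded solution of the heat equation with $h=\phi$ at time $t_0$. By the maximum principle,
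\begin{equation}\label{compare}
C^{-1}h\le\phi\le Ch .
\end{equation}

\emph{The upper bound.} Put $L_j=|\log\phi(p_j,t_j)|$ and $\nu=(t_*-t_0)^{-1/2}$. Rescale the flow by $L_j$ about $(p_j,t_j)$, and let $y$ be the signed distance from the orbit of $p_j$ at rescaled time $0$. Let $\phi_j$ and $h_j$ be $\phi$ and $h$ divided by $\phi(p_j,t_j)$. Since $p_j\to\infty$ and $L_j\to\infty$, these functions solve linear equations whose coefficients converge locally uniformly to those of the heat equation on $\R\times(-\infty,0]$.

By \eqref{hamilton}, the function $\sqrt{\log(h_{\max}/h)}$ has Lipschitz constant $\frac12(t-t_0)^{-1/2}$ for the original metric. This has two consequences. First, locally uniformly in $y$,
\[
|\log h_j(y,0)|\le C+\nu|y|+o(1).
\]
Second, $\max\{\log h_j,0\}$ is uniformly Lipschitz in $y$ on compact time intervals. If $h_j(0,\tau)$ were very large for some $\tau$ in a fixed interval $[-\tau_0,0]$, then $h_j(\cdot,\tau)$ would be very large on $|y|\le1$. Comparison with a fixed subsolution would make $h_j(0,0)$ very large, contrary to \eqref{compare}. So $h_j$ and $\phi_j$ are locally uniformly bounded on $\R\times(-\infty,0]$.

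By parabolic $W^{2,p}$ estimates, a subsequence of $\phi_j$ converges, together with $\partial_y\phi_j$, to a nonnegative ancient solution $\Phi$ of the heat equation on $\R$. It satisfies $|\log\Phi(y,0)|\le C+\nu|y|$. By Widder's theorem \cite{Widder}, a nonnegative solution on a strip is the convolution of the heat kernel with a positive measure. So $\log\Phi(y,0)+y^2/4\tau_0$ is convex for every $\tau_0>0$, and hence $\log\Phi(\cdot,0)$ is convex. The growth bound then forces $|\partial_y\log\Phi(\cdot,0)|\le\nu$. Since
\[
\frac{q}{\phi\sqrt{L_j}}(p_j,t_j)=-\partial_y\log\phi_j(0,0),
\]
letting $t_0\to0$ gives the first claim.

\emph{The lower bound.} Under the hypotheses of Theorem \ref{thm3} we take $t_0=0$, so that $h(\cdot,0)$ has compact support. By \eqref{comm} and the maximum principle, $h_s\le0$. Away from $\oo$ we have $|A|\le Cq\le C\sqrt\phi$, so $A\to0$ at infinity uniformly on $[0,T']$. Given $\varepsilon>0$, fix an orbit beyond which $h(\cdot,0)=0$ and $(1+\varepsilon)(1-t|A|^2)\ge1$. Let $z$ be the $g(t)$-distance from this orbit, defined on its exterior, and let $H_0$ be its mean curvature. By \eqref{ric},
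\[
\heat z=-H_0+\int_0^z|A|^2\,ds\le C_0
\]
for some $C_0\ge0$, since $\int|A|^2ds\le C\int q\,ds$. The function $Z=-2(1+\varepsilon)t\,h_s-(z-C_0t)h$ satisfies
\[
\heat Z\ge-2h_s\big((1+\varepsilon)(1-t|A|^2)-1\big)\ge0,
\]
and $Z\ge0$ on the parabolic boundary. Hence $-h_s/h\ge(z-C_0t)/(2(1+\varepsilon)t)$.

The Lipschitz bound above gives $z(p_j,t_j)\ge2\sqrt{t_jL_j}-C$. So $-\partial_y\log h_j(y,0)\ge\nu/(1+\varepsilon)-o(1)$ for $y\ge0$. By \eqref{compare}, $\log\Phi(y,0)\le C-\nu y/(1+\varepsilon)$ for $y\ge0$. Convexity gives $\partial_y\log\Phi(0,0)\le-\nu/(1+\varepsilon)$, and we let $\varepsilon\to0$.
\end{proof}

\subsection{From infinity to the origin.}
For $t>0$ we have $q>0$, so we may use $\phi\in(0,U(t))$ as the space variable. In the original coordinates, \eqref{comm} and \eqref{equ} give
\[
q_t=q_{ss}-\frac{q}{2u}q_s+\frac{q^3}{4u^2}-|\Ao|^2q+E_s,\qquad \phi_t=E_\infty-E-q_s-\frac{q^2}{2u}.
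\]
In the coordinates $(\phi,t)$, with $u=U(t)-\phi$, this becomes
\begin{equation}\label{eqq}
\frac{q_t}{q}=q^2\,\frac{q_{\phi\phi}}{q}+\Big(\frac{q^2}{u}+E-E_\infty\Big)\frac{q_\phi}{q}+\frac{q^2}{4u^2}-|\Ao|^2+\frac{E_s}{q}.
\end{equation}

\begin{proposition}\label{transport}
There is $K\ge4$, and for every sufficiently small $\eta>0$ there is $t_\eta<T$, with the following property. Let $t_1\in[t_\eta,T)$ and $U_1=U(t_1)$. Let $P:(0,U_1]\to(0,\infty)$ be smooth, increasing and concave, with
\begin{equation}\label{adm}
P(\phi)^2\le\eta\,\phi^{3/2}U_1^{-1/2}.
\end{equation}
\begin{itemize}
\item[(i)] Suppose that $P(\phi)\ge\phi$, that $q\le P(\phi)$ at time $t_1$, and that $\limsup_{\phi\to0}q/P<1$ uniformly on compact subintervals of $[t_1,T)$. Then
\[
\liminf_{t\nearrow T}R(\oo,t)\,P(U(t))^2\ge16e^{-2K\eta}.
\]
\item[(ii)] Suppose that $g_0\in\N$, that $PP''\ge-\eta/U_1$, that $q\ge P(\phi)$ at time $t_1$ wherever $u\ge P(\phi)^2$, and that $\liminf_{\phi\to0}q/P>1$ uniformly on compact subintervals of $[t_1,T)$. Then
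\[
\limsup_{t\nearrow T}R(\oo,t)\,P(U(t))^2\le16e^{2K\eta}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We fix $K$ below and always take $K\eta\le1/6$. On $\mathcal D=\{t_1\le t<T,\ u\ge2KP(\phi)^2\}$ define
\[
q^\pm=Pe^{\pm\theta},\qquad\theta=K\frac{P^2}{u}+K\eta\Big(1-\frac{u^\delta}{U_1^\delta}\Big).
\]
We claim that $q<q^+$ on $\mathcal D$ in case (i), and that $q>q^-$ on $\mathcal D$ in case (ii). By hypothesis this holds at time $t_1$, and near $\phi=0$ on compact time intervals. If the claim fails, there is a first time at which $q$ touches the barrier. We exclude interior and boundary touching in turn.

\emph{Step 1: interior touching.} Put
\[
N=u^{\delta-1}U_1^{-\delta},\qquad\Sigma=\frac{P^2}{u^2}+\eta N .
\]
Choose $t_\eta\ge T/2$ so close to $T$ that, for $t\ge t_\eta$, we have $U'\le-2$, $3K|E-E_\infty|\le1$ and $CU^\delta\le\eta$. Here $C$ is the constant of Lemma \ref{errors} for $t_0=T/2$. Then $u\le U_1$ and $Cu^{\delta-1}\le\eta N$, and
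\[
U_1^{-1}\le(uU_1)^{-1/2}\le N\le u^{-1}.
\]
Concavity gives $\phi P'\le P$. With \eqref{adm} we obtain
\[
PP'\le\eta,\qquad PP'/u\le\Sigma .
\]
For the second bound, note that $PP'/u\le P^2/u^2$ if $u\le\phi$, while $PP'/u\le\eta(uU_1)^{-1/2}$ if $u\ge\phi$. Next,
\begin{align*}
\theta_t&=-KU'\Big(\frac{P^2}{u^2}+\eta\delta N\Big)\ge2K\delta\,\Sigma,\\
\theta_\phi&=K\Big(\frac{2PP'}{u}+\frac{P^2}{u^2}+\eta\delta N\Big)\le\min\{3K\Sigma,\ 1/u\},\\
\theta_{\phi\phi}&=K\Big(\frac{2P'^2+2PP''}{u}+\frac{4PP'}{u^2}+\frac{2P^2}{u^3}+\frac{\eta\delta(1-\delta)N}{u}\Big),
\end{align*}
and $0<\theta\le1$. Using $KPP'\le1/6$ and $KP^2/u\le1/2$, we find
\[
P^2\,\frac{q^\pm_{\phi\phi}}{q^\pm}=PP''\pm2PP'\theta_\phi+P^2\theta_\phi^2\pm P^2\theta_{\phi\phi}
=PP''\Big(1\pm\frac{2KP^2}{u}\Big)+\mathcal R,\qquad|\mathcal R|\le6\Sigma .
\]
The term with $PP''$ is nonpositive in case (i), and it is at least $-\eta/U_1\ge-\Sigma$ in case (ii).

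At an interior touching point, $q=q^\pm$ and $|q_\phi/q|\le P'/P+\theta_\phi$. So, by Lemma \ref{errors},
\[
\frac{q^2}{u}\Big|\frac{q_\phi}{q}\Big|\le2e^2\Sigma,\qquad|E-E_\infty|\,\Big|\frac{q_\phi}{q}\Big|\le2\Sigma,\qquad\frac{q^2}{u^2}\le e^2\Sigma .
\]
In case (i) we have $q\ge P\ge\phi$, so $E_s/q\le2\Sigma$. In case (ii) we have $E_s/q\ge-\Sigma$ and $|\Ao|^2\le\frac94\Lambda^2e^2\Sigma$. Insert these bounds in \eqref{eqq}, together with $\pm(q_{\phi\phi}-q^\pm_{\phi\phi})\le0$. We get $\pm q_t/q\le C_2\Sigma$, where $C_2$ does not depend on $K$, $\eta$, $t_1$ or $P$. But at a first touching point $\pm q_t/q\ge\theta_t\ge2K\delta\Sigma$. We now fix $K\ge4$ with
\[
2K\delta>C_2,\qquad K>eC_B ,
\]
where $C_B$ is the constant in \eqref{bryant}. This excludes interior touching.

\emph{Step 2: boundary touching.} We show that a first touching point cannot satisfy $u=2KP^2$ if $\eta$ is small and $t_1$ is close to $T$. Otherwise there is a sequence of such points, with $\eta_j\to0$, starting times tending to $T$, and functions $P_j$. At these points $u\le2K\eta_jU$ by \eqref{adm}. Rescale so that $P_j(\phi)=1$ at the touching point. There $u=2K$ and $q\to e^{\pm1/2}$, so $w$ has a limit in $(0,1)$. By Proposition \ref{blowup} the rescaled flows subconverge to the Bryant soliton.

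On compact subsets of the final time slice $\phi/U\to1$, and so $P_j(\phi)\to1$ because $0\le\phi P_j'\le P_j$. The barrier inequality passes to the limit and gives $\pm\log q\le K/u$ for $u>2K$. Letting $u\to\infty$ gives $\pm\log q_\infty\le0$. At the base point, where $q^2/u\le e/2K\le1$, estimate \eqref{bryant} now yields
\[
\frac12\le\pm\log\frac{q}{q_\infty}\le\frac{eC_B}{2K}<\frac12 .
\]
This contradiction proves the claim.

\emph{Step 3: the curvature at the origin.} Let $t_j\nearrow T$ and $a_j=\sqrt{R(\oo,t_j)}\,P(U(t_j))$. In case (ii) the sequence $a_j$ is bounded. Indeed, on the orbit where $u=2KP(\phi)^2$ we have $w\ge1/(2e\sqrt{2K})$ and $\phi\ge U/2$. So Lemma \ref{core} gives $R(\oo,t)\le C/P(\phi)^2\le4C/P(U)^2$.

In both cases it therefore suffices to consider subsequences with $a_j\to a<\infty$. Rescale by $R(\oo,t_j)$. By (II) the limit is the Bryant soliton with $q_\infty=4$. Since $U(t_j)R(\oo,t_j)\to\infty$, we have $\phi/U\to1$ on compact sets, and so the rescaled $P(\phi)$ tends to $a$. For $u>2Ka^2$ the claim gives
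\[
q\le a\,e^{Ka^2/u+K\eta}\ \text{ in case (i)},\qquad q\ge a\,e^{-Ka^2/u-K\eta}\ \text{ in case (ii)}.
\]
Letting $u\to\infty$ we get $a\ge4e^{-K\eta}$ and $a\le4e^{K\eta}$, respectively.
\end{proof}

\section{Proofs of the main results}

\subsection{Classification of singularities.}

\begin{proof}[Proof of Theorem \ref{thm1}]
The alternatives are mutually exclusive, and one of them holds by Proposition \ref{dichotomy}. Let $|\Rm|(p_j,t_j)\to\infty$. Then $t_j\to T$, and $u(p_j,t_j)\to0$ by Lemma \ref{curv}. After passing to a subsequence, one of two cases occurs.

If $w(p_j,t_j)\le1/2$, then Proposition \ref{blowup} gives a cylinder or a Bryant soliton at the scale $u(p_j,t_j)$. Neither has flat points, so this scale is comparable to $|\Rm|(p_j,t_j)^{-1}$.

If $w(p_j,t_j)>1/2$, which includes the case $p_j=\oo$, then $w>1/2$ between $\oo$ and $p_j$ by Lemma \ref{concave}(c). So $s(p_j,t_j)\le2v(p_j,t_j)\to0$, and (B) forces $r(t_j)\to0$. The points $p_j$ lie inside the orbit defining $r(t_j)$, so they stay in a compact part of the Bryant soliton given by (A).
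\end{proof}

\subsection{The blow-up rate.}
For $B,\tau>0$ let
\[
P_{B,\tau}(\phi)=\phi\,\sqrt{\ell/\tau},\qquad\ell=\log(1+B/\phi).
\]
With $\zeta=B/(B+\phi)\le\min\{1,\ell\}$, one computes
\[
\sqrt\tau\,P_{B,\tau}'=\sqrt\ell-\frac{\zeta}{2\sqrt\ell}>0,\qquad
\tau P_{B,\tau}P_{B,\tau}''=-\frac{\zeta^2}{2}-\frac{\zeta^2}{4\ell}\in(-1,0).
\]
Also $\tau P_{B,\tau}^2\le B^{1/2}\phi^{3/2}$, and $P_{B,\tau}$ increases with $B$. For every $B$ we have $P_{B,\tau}^2\sim\phi^2|\log\phi|/\tau$ as $\phi\to0$. So Lemma \ref{global} gives
\begin{equation}\label{PU}
P_{B,\tau}(U(t))^2\sim\frac{16}{\tau}\,(T-t)^2\,|\log(T-t)|\qquad\text{as }t\nearrow T.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
We already know that $T<\infty$, that (II) holds, and that $\sup u=U\sim4(T-t)$. On the Bryant soliton $R$ is largest at the tip. Outside a large rescaled ball about $\oo$, the product $uR(\oo,t)$ is large because $u$ is monotone, so $|\Rm|/R(\oo,t)$ is small by Lemma \ref{curv}. Hence $\sup R\sim R(\oo,t)$.

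To prove \eqref{lower}, fix a small $\eta$ and any $\tau\in(0,T)$. Choose $t_1>\max\{\tau,t_\eta\}$ so close to $T$ that $P_0(\phi)=\eta^{1/2}\phi^{3/4}U_1^{-1/4}$ satisfies $P_0\ge2\phi$ on $(0,U_1]$, and $P_0\ge2q$ at time $t_1$. This is possible by Lemma \ref{small}. Define $P$ by
\[
\frac1P=\frac1{P_0}+\frac1{P_{B,\tau}} .
\]
The map $(x,y)\mapsto xy/(x+y)$ is increasing and concave, so $P$ is increasing and concave. It satisfies \eqref{adm}, and $P\sim P_{B,\tau}$ as $\phi\to0$. By Lemma \ref{gauss},
\[
\limsup_{\phi\to0}\,q/P\le\sqrt{\tau/t_1}<1
\]
uniformly on compact subintervals of $[t_1,T)$.

In particular, for $B=1$ there is $\phi_0>0$ such that $q\le P$ at time $t_1$ wherever $\phi\le\phi_0$. This remains true when $B$ increases. For large $B$ we also have $P_{B,\tau}\ge2\phi$ on $(0,U_1]$, and $P_{B,\tau}\ge2q$ at time $t_1$ wherever $\phi\ge\phi_0$. Then $P\ge\phi$, and $q\le P$ everywhere at time $t_1$. Proposition \ref{transport}(i) and \eqref{PU} give
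\[
\liminf_{t\nearrow T}\,(T-t)^2|\log(T-t)|\,R(\oo,t)\ge\tau e^{-2K\eta}.
\]
Let $\eta\to0$ and $\tau\nearrow T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix a small $\eta$ and any $\tau>T$. Choose $t_1\ge t_\eta$ with $U_1\le\eta\tau$, and let $P=P_{B,\tau}$. Then $PP''\ge-\eta/U_1$, and \eqref{adm} holds for small $B$. By Lemma \ref{gauss},
\[
\liminf_{\phi\to0}\,q/P\ge\sqrt{\tau/T}>1
\]
uniformly on compact subintervals of $[t_1,T)$.

So for $B=1$ there is $\phi_0>0$ such that $q\ge P$ at time $t_1$ wherever $\phi\le\phi_0$. This remains true when $B$ decreases. Near $\oo$ we have $w\ge1/2$, so $q\ge\sqrt u\ge P$ wherever $u\ge P^2$. On the remaining compact annulus $q$ has a positive lower bound, so $q\ge P$ there once $B$ is small. Proposition \ref{transport}(ii) and \eqref{PU} give
\[
\limsup_{t\nearrow T}\,(T-t)^2|\log(T-t)|\,R(\oo,t)\le\tau e^{2K\eta}.
\]
Let $\eta\to0$ and $\tau\searrow T$, and combine the result with \eqref{lower}.
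\end{proof}

\section{An application to standard solutions}

\begin{proof}[Proof of Corollary \ref{cor}]
For $g=ds^2+v^2g_{S^n}$ we keep the notation $u=v^2$, $w=v_s$, $q=u_s$ and $Y=vv_{ss}$. Now $H=nw/v$, and $F$, $E$ and $\Ao$ vanish identically. The preceding arguments use the dimension only through the formulas that we now list. Equations \eqref{equ}, \eqref{eqH}, \eqref{eqw}, \eqref{eqY} and \eqref{eqq} become
\begin{align*}
\heat u&=-q^2/u-2(n-1),\\
\heat H&=\big(2(n-1)/u-|A|^2\big)H,\\
w_t&=w_{ss}+(n-2)\frac wvw_s+\frac{(n-1)(1-w^2)}{u}\,w,\\
Y_t&=Y_{ss}+(n-4)\frac wvY_s-\frac1u\big(2Y^2+4(n-2)w^2Y+2(n-1)w^2(1-w^2)\big),\\
q_t&=q^2q_{\phi\phi}+\frac{q^2}{u}q_\phi+\Big(1-\frac n4\Big)\frac{q^3}{u^2}.
\end{align*}
The first two show that $T<\infty$, that $H\ge0$ is preserved, and that $U'=-2(n-1)\le-2$. In Lemma \ref{grad} we choose $k$ with $R\ge-n(n+1)k$ and take $m=v^{n-1}(1+ku-w^2)$, for which $m_s=v^nw\,(R/n+(n+1)k)$.

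For $n\ge2$ the terms in the equations for $w$ and $Y$ have the signs used in Section 5 and in Lemma \ref{global}. The classification of limits in Proposition \ref{blowup} follows from \cite{Bre} for $n=2$ and from \cite{LZ} for $n\ge3$. In Proposition \ref{transport} the coefficient of $q^3/u^2$ affects only the constant $C_2$.

Finally, the first estimate in \eqref{bryant} holds for all $n\ge2$, and $q_\infty=2(n-1)/\sqrt{R(\oo)}$. Since $U=2(n-1)(T-t)$, the number $16$ is replaced by $4(n-1)^2$ both in Proposition \ref{transport} and in \eqref{PU}. It cancels as before, and we obtain \eqref{lower} and \eqref{exact}.

The initial metric of the standard solution is rotationally symmetric, has nonnegative curvature, and is a round cylinder outside a compact set. So $v$ is concave and eventually constant, and hence nondecreasing.
\end{proof}

\end{document}
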